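\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\sn}{\mathrm{sn}}
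\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Serre's problem for spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a complex affine spherical $G$-variety $X$, not necessarily normal, we show that all vector bundles on $X$ come from the closed orbit if and only if the variety of pairs $(x,\xi)\in X\times\operatorname{Lie}G$ with $\xi\cdot x=0$ is seminormal. The seminormalization of this variety also computes $K_0(X)$ and the Du Bois cohomology of $X$. If the open orbit has minimal rank, the condition reduces to the seminormality of $X$, as in Gubeladze's theorem on toric varieties. In particular, projective modules are free over the coordinate rings of cones over flag varieties, of determinantal varieties, and of normal reductive monoids with zero.
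\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Throughout, the ground field is $\C$. By the theorem of Quillen and Suslin, every algebraic vector bundle on an affine space is trivial. Gubeladze \cite{Gub} settled the same question for all affine toric varieties, normal or not: such a variety has only trivial vector bundles if and only if it is seminormal. The aim of this paper is to replace the torus by an arbitrary connected reductive group $G$.

We call an irreducible $G$-variety \emph{spherical} if a Borel subgroup has a dense orbit in it; normality is not required. Altmann, Kiritchenko and Petersen \cite{AKP} study the embeddings of a spherical space $G/H$ through the action of the torus $\TT=(N_G(H)/H)^\circ$. They obtain a description close to the toric one when $G/H$ has \emph{minimal rank}, that is, when $\rk(G/H)=\rk G-\rk H$. Both the torus and the rank condition play a role for vector bundles. If $X$ is affine and spherical, then a one-parameter subgroup of $\TT$ contracts $X$ onto its closed orbit $O_0$, see Lemma \ref{lem-contraction}. This gives a retraction $\rho:X\to O_0$, and Serre's problem for $X$ asks whether every vector bundle is a pullback under $\rho$. If $X$ has a $G$-fixed point, it asks whether every vector bundle is trivial.

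\subsection{}
The answer is governed by the \emph{isotropy variety}
$$
I_X:=\{(x,\xi)\in X\times\fg\mid \xi\cdot x=0\},\qquad \fg=\operatorname{Lie}G,
$$
taken with its reduced structure. Let $I_X^{\sn}$ be its seminormalization. The quotient $N_X:=\C[I_X^{\sn}]/\C[I_X]$ is a non-negatively graded module over $\C[\fg]$. Let $\fm\subset\C[\fg]$ be the ideal of the origin.

\begin{theorem}\label{thm-main}
Let $X$ be an affine spherical variety with closed orbit $O_0$.

{\rm 1)} We have $K_0(X)\cong K_0(O_0)\oplus N_X/\fm N_X$, and $K_n(X)=0$ for $n<0$.

{\rm 2)} The following conditions are equivalent:
\begin{enumerate}
\item[(a)] every vector bundle on $X$ is the pullback of a vector bundle on $O_0$;
\item[(b)] the map $\rho^*:K_0(O_0)\to K_0(X)$ is surjective;
\item[(c)] the variety $I_X$ is seminormal.
\end{enumerate}

{\rm 3)} If these conditions hold for $X$, then they hold for every orbit closure in $X$.
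\end{theorem}

In minimal rank the criterion takes exactly the form it has for toric varieties.

\begin{theorem}\label{thm-minimal}
If the open orbit of $X$ has minimal rank, then the conditions {\rm (a)--(c)} hold if and only if $X$ is seminormal.
\end{theorem}

\begin{corollary}\label{cor-classical}
All vector bundles are trivial on
\begin{enumerate}
\item[(i)] normal affine horospherical varieties with a fixed point, such as the affine cones over flag varieties $G/P$;
\item[(ii)] normal reductive monoids with zero;
\item[(iii)] orbit closures in spherical modules, such as quadric cones and the varieties of generic, symmetric or skew-symmetric matrices of bounded rank.
\end{enumerate}
\end{corollary}

The rank hypothesis in Theorem \ref{thm-minimal} cannot be omitted. For example, if $H\subsetneq G$ is a connected reductive spherical subgroup with $\rk H=\rk G$, then $G/H\times\C^*$ has a normal affine embedding with a fixed point and a non-trivial vector bundle, see Proposition \ref{prop-counter}. Outside minimal rank, we leave open the translation of (c) into the language of colored cones.

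\subsection{}
The relation between $K$-theory and Du Bois complexes that we use is due to Corti\~nas, Haesemeyer and Weibel \cite{CHW}. It was worked out for cones over projective varieties in \cite{CHWW2,PS} and for isolated hypersurface singularities in \cite{She}. The first Du Bois complexes of generic determinantal varieties are studied in \cite{KPR}. Our computation of these complexes builds on the vanishing theorems of Broer \cite{Bro} and Brion \cite{Bri}, from which we take the bundle of isotropy Lie algebras on a smooth toroidal variety and its Koszul resolution. The new observation is that these bundles, taken for all orbits of a singular variety $X$, glue to $I_X^{\sn}$. For smooth projective $X$, the scheme underlying $I_X$ appears in the work of Hausel and Rychlewicz \cite{HR} on equivariant cohomology.

\subsection{}
Sections \ref{sec-spherical} and \ref{sec-DB} collect what we need about spherical varieties and Du Bois complexes. Section \ref{sec-isotropy} proves all of Theorem \ref{thm-main} except for the implication (b)$\Rightarrow$(a). That implication is proved in Section \ref{sec-unstable}, which is the only place where motivic homotopy theory is used. Section \ref{sec-minimal} deals with minimal rank, and Section \ref{sec-examples} contains the examples.

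\section{Spherical varieties}\label{sec-spherical}

Varieties are reduced but may be reducible. A spherical variety has finitely many orbits, all of them spherical, and exactly one of them is closed if the variety is affine. We refer to \cite{Kno} and \cite[Section 3]{AKP} for the general theory.

\subsection{Toroidal resolutions}\label{sub-toroidal}
Let $Y$ be a smooth toroidal embedding, and let $D=\sum D_j$ be the complement of the open orbit. Then $D$ has simple normal crossings, each $D_j$ is smooth and toroidal with boundary $(D-D_j)|_{D_j}$, and the action map $\fg\otimes\cO_Y\to T_Y(-\log D)$ is surjective \cite{BB}.

Every projective spherical variety $\overline X$ admits a resolution $\pi:Y\to\overline X$ with $Y$ toroidal which is a composition of blowups with $G$-stable centers outside the open orbit. Indeed, resolve $\overline X$ equivariantly, and then resolve the rational map to some projective toroidal embedding; an embedding that dominates a toroidal one is toroidal. For such a $\pi$ there is an effective divisor $E_\pi$ supported on $D$ such that $-E_\pi$ is $\pi$-ample. Affine spherical varieties are resolved by restriction from an equivariant projective closure.

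\subsection{Minimal rank}
The following facts rest on the work of Ressayre.

\begin{lemma}\label{lem-Ressayre}
Let $G/H$ be of minimal rank.

{\rm 1)} If a projective variety has dense orbit $G/H$, then all of its orbits have minimal rank.

{\rm 2)} There are a parabolic subgroup $Q$ with Levi decomposition $Q^uL$ and a reductive subgroup $K\subseteq L$ such that $H=Q^uK$. The group $[K^\circ,K^\circ]$ has finite index in its normalizer in $[L,L]$, and $H^*(L/K^\circ,\C)\to H^*(L,\C)$ is injective.
\end{lemma}

\begin{proof}
1) For toroidal embeddings this is \cite[Lemma 2.1]{Res}. By (\ref{sub-toroidal}) it remains to see that minimal rank passes to equivariant images $O'$ of an orbit $O$. By \cite[Proposition 2.4]{Res}, minimal rank means that all fixed points of a maximal torus in a complete toroidal embedding lie in closed orbits. Extend $O\to O'$ to a morphism between such embeddings. Fixed points lift along it by Borel's theorem, and the claim follows.

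2) The first assertion is \cite[Proposition 3.1]{Res}, and $L/K$ is again of minimal rank. By the classification in \cite{Res}, the pair of Lie algebras of $(L,K)$ is a direct sum of an abelian pair and of pairs
$$
(\mathfrak s,\mathfrak s),\ (\mathfrak s\oplus\mathfrak s,\mathfrak s),\ (\mathfrak{sl}_{2n},\mathfrak{sp}_{2n}),\ (\mathfrak{so}_{2n},\mathfrak{so}_{2n-1}),\ (\mathfrak{so}_7,\mathfrak g_2),\ (\mathfrak e_6,\mathfrak f_4)
$$
with $\mathfrak s$ simple. In each of these six cases the subalgebra is self-normalizing, and all of its invariant polynomials extend to invariant polynomials of the larger algebra. The latter property implies the injectivity in cohomology \cite[Chapters X and XI]{GHV}.
\end{proof}

\subsection{Contracting to the closed orbit}
The next lemma is known to experts.

\begin{lemma}\label{lem-contraction}
If $X$ is affine and spherical, then the algebra $\C[X]$ has a non-negative $G$-stable grading whose positive part is the ideal of $O_0$.
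\end{lemma}

\begin{proof}
First let $X$ be normal, and write $\C[X]=\bigoplus_{\lambda\in\Gamma}V_\lambda$. Identify weights and coweights by a rational scalar product invariant under the Weyl group. The valuation cone is $\cV=\{v\mid(\sigma_i,v)\le0\}$. Here the spherical roots $\sigma_i$ are linearly independent non-negative combinations of simple roots with pairwise non-positive scalar products.

Choose $v\in\cV$ with center $O_0$. Then $(\lambda,v)\ge0$ on $\Gamma$, and the ideal of $O_0$ is the sum of the $V_\lambda$ with $(\lambda,v)>0$. Write $v=v_0-\sum c_i\sigma_i$ with $v_0$ orthogonal to all $\sigma_i$. The inverse of the Gram matrix of the $\sigma_i$ has non-negative entries, so $c_i\ge0$. Hence $(\lambda,v_0)\ge(\lambda,v)$ for dominant $\lambda$. After scaling, $v_0\in\cV\cap-\cV$ is a one-parameter subgroup of $\TT$, cf.\ \cite[Lemma 4.1 and Proposition 4.3]{AKP}. It defines the grading in which $V_\lambda$ has degree $(\lambda,v_0)\ge0$. The positive part is a proper $G$-stable ideal containing the ideal of $O_0$, so the two are equal.

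In general, $\C[X]$ is a $G$-submodule of its multiplicity free normalization, hence a graded subalgebra. Its positive part is the ideal of the image of the closed orbit.
\end{proof}

The inclusion of the degree zero part defines $\rho:X\to O_0$. The grading defines a homotopy $h:X\times\A^1\to X$ with $h(x,1)=x$, $h(x,0)=\rho(x)$ and $\rho(h(x,t))=\rho(x)$.

\section{Du Bois complexes and $K$-theory}\label{sec-DB}

\subsection{}\label{sub-DB}
For an affine variety $X$, the ring $\C[X^{\sn}]$ consists of those functions $X(\C)\to\C$ which become regular after pullback along some proper surjective morphism. They pull back to regular functions on every smooth variety over $X$.

If $X_\bullet\to X$ is a proper hypercovering by smooth varieties, then
$$
R\Gamma(X,\DB^q):=R\Gamma(X_\bullet,\Omega^q_{X_\bullet})
$$
does not depend on $X_\bullet$ \cite{DB}, and it computes the cdh cohomology of $\Omega^q_{/\C}$ \cite[Lemma 2.1]{CHWW1}. For affine $X$ we have $H^0(X,\DB^0)=\C[X^{\sn}]$. For a closed subvariety $Z\subseteq X$, let $R\Gamma(X,Z;\DB^q)$ be the homotopy fiber of the restriction to $Z$. Suppose that $Y\to X$ is proper and an isomorphism over $X\setminus Z$, that $Y$ is smooth, and that the reduced preimage $D$ of $Z$ is a simple normal crossing divisor. Then
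\begin{equation}\label{eq-excision}
R\Gamma(X,Z;\DB^q)\cong R\Gamma(Y,D;\DB^q)\cong R\Gamma\big(Y,\Omega^q_Y(\log D)(-D)\big).
\end{equation}

\subsection{}
Let $\cF(X)$ be the homotopy fiber of the map $K(X)\to KH(X)$ to homotopy invariant $K$-theory.

\begin{proposition}\label{prop-CHW}
Let $X$ be an affine variety with $H^p(X,\DB^q)=0$ for $p>q$. Then $\pi_n\cF(X)=0$ for $n<0$, and
$$
\pi_0\cF(X)\cong\coker\Big(\C[X]\to\bigoplus_{p\ge0}H^p(X,\DB^p)\Big).
$$
\end{proposition}

\begin{proof}
By \cite[Theorem 1.6]{CHW}, $\cF(X)$ is the cofiber of the map from the cyclic homology $HC(X/\Q)$ to its cdh-fibrant version. By \cite[Theorem 2.2]{CHW}, the $n$-th homotopy group of the latter is $\prod_i\mathbb H^{2i-n}_{\mathrm{cdh}}(X,\Omega^{\le i}_{/\Q})$. The cdh sheaf $\Omega^q_{/\Q}$ is filtered with quotients $\Omega^a_{\C/\Q}\otimes\Omega^{q-a}_{/\C}$, see \cite[Lemma 4.2]{CHW}. So $H^p_{\mathrm{cdh}}(X,\Omega^q_{/\Q})$ vanishes for $p>q$ and equals $H^p(X,\DB^p)$ for $p=q$. Therefore the product is zero for $n<0$, and it is $\bigoplus_iH^i(X,\DB^i)$ for $n=0$. Finally, $HC_0(X/\Q)=\C[X]$, and $HC_n(X/\Q)=0$ for $n<0$.
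\end{proof}

\section{The isotropy variety gives the stable picture}\label{sec-isotropy}

\subsection{The Koszul complex}\label{sub-Koszul}
For a smooth $G$-variety $V$, contraction with the vector fields from $\fg$ turns
$$
\cK_V:=\bigoplus_q\Omega^q_V\otimes\C[\fg],\qquad\text{with $\Omega^q_V\otimes\C[\fg]$ in degree $-q$,}
$$
into a complex. It is functorial for equivariant morphisms and has a natural augmentation to $\cO_{I_V}$. The differential preserves weights if $\Omega^q_V\otimes\C[\fg]_j$ is given weight $q+j$.

By equivariant resolution of singularities, the hypercoverings of a $G$-variety $X$ in (\ref{sub-DB}) can be chosen $G$-equivariant, and compatibly with equivariant morphisms. We put $C(X):=R\Gamma(X_\bullet,\cK_{X_\bullet})$. In each weight, this complex has a finite filtration with quotients $R\Gamma(X,\DB^q)[q]\otimes\C[\fg]_j$. Hence it is a well defined object of the derived category of graded $\C[\fg]$-modules. The contraction vanishes modulo $\fm$, so
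\begin{equation}\label{eq-Koszul}
C(X)\otimes^L_{\C[\fg]}\C\cong\bigoplus_qR\Gamma(X,\DB^q)[q],
\end{equation}
with the $q$-th summand in weight $q$. We define $C(X,Z)$ as the homotopy fiber of $C(X)\to C(Z)$.

\subsection{The bundle of isotropy algebras}\label{sub-R}
We recall a construction from \cite{Bri}. Let $Y$ be smooth and toroidal with boundary $D$, and let $R_Y\subseteq Y\times\fg$ be the kernel of the surjection onto $T_Y(-\log D)$. This is a vector bundle over $Y$. It is contained in $I_Y$ and agrees with $I_Y$ over the open orbit. The logarithmic complex $\Omega_Y^\bullet(\log D)\otimes\C[\fg]$ is the Koszul resolution of $\cO_{R_Y}$. By adjunction, the canonical bundle of $R_Y$ is the pullback of $\omega_Y\otimes\det T_Y(-\log D)=\cO_Y(-D)$.

\begin{theorem}\label{thm-DB}
Let $X$ be an affine $G$-variety with finitely many orbits, all of them spherical. Then
$$
H^p(X,\DB^q)\cong\Tor^{\C[\fg]}_{q-p}\big(\C[I_X^{\sn}],\C\big)_q .
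$$
In particular, this group vanishes for $p>q$. Moreover, $\C[I_X^{\sn}]\to\C[I_Z^{\sn}]$ is surjective for every closed $G$-stable subvariety $Z\subseteq X$.
\end{theorem}

\begin{proof}
A proper surjective equivariant morphism $V'\to V$ induces a proper surjection $I_{V'}\to I_V$. Indeed, if $\xi\cdot x=0$, then the connected commutative algebraic group generated by $\xi$ fixes $x$, so it has a fixed point in the fiber over $x$. Apply this to $X_0\to X$ and to $X_1\to X_0\times_XX_0$. We see that a regular function on $I_{X_0}$ whose two pullbacks to $I_{X_1}$ agree is an element of $\C[I_X^{\sn}]$. Thus the augmentations give a natural map
$$
\alpha_X:H^0C(X)\to\C[I_X^{\sn}].
$$
In view of \eqref{eq-Koszul}, it suffices for the first assertion to show that $C(X)$ is concentrated in degree zero and that $\alpha_X$ is bijective. We use induction on the number of orbits.

Let $O$ be an open orbit and $Z=X\setminus O$. Let $Y\to\overline O$ be a toroidal resolution, and write $R=R_Y$. The isomorphisms \eqref{eq-excision} come from maps which commute with contractions. Hence (\ref{sub-R}) gives
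$$
C(X,Z)\cong R\Gamma\big(Y,\Omega^\bullet_Y(\log D)(-D)\otimes\C[\fg]\big)\cong R\Gamma(R,\cO_R(-D)).
$$
Now $\cO_R(-D)$ is the canonical bundle of $R$, and $R\to X\times\fg$ is proper and birational onto its affine image. By the theorem of Grauert and Riemenschneider, $C(X,Z)$ is concentrated in degree zero. By induction, so is $C(X)$. We obtain a commutative diagram with exact rows
$$
\begin{CD}
0@>>>H^0(R,\cO_R(-D))@>>>H^0C(X)@>>>H^0C(Z)@>>>0\\
@.@VV\beta V@VV\alpha_XV@VV\alpha_ZV\\
0@>>>J@>>>\C[I_X^{\sn}]@>>>\C[I_Z^{\sn}],
\end{CD}
$$
where $J$ consists of the functions vanishing on $I_Z$. Pullback to the smooth variety $R$ defines an injection $J\to H^0(R,\cO_R(-D))$. Its composition with $\beta$ is the identity, as one sees by restricting to $O$. So $\beta$ is bijective. Since $\alpha_Z$ is bijective by induction, $\alpha_X$ is bijective, and the last map of the lower row is surjective. An arbitrary closed $G$-stable subvariety is reached from $X$ by removing open orbits one at a time, which proves the last assertion.
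\end{proof}

\subsection{The Grothendieck group}\label{sub-K0}
Let $X$ be affine and spherical. The homotopy $h$ shows that $KH(X)\simeq KH(O_0)\simeq K(O_0)$, so $K(X)\simeq K(O_0)\oplus\cF(X)$. By Theorem \ref{thm-DB}, Proposition \ref{prop-CHW} applies, and $\bigoplus_pH^p(X,\DB^p)=\C[I_X^{\sn}]/\fm\,\C[I_X^{\sn}]$. As $\C[I_X]$ is generated by $\C[X]$ over $\C[\fg]$, we get
\begin{equation}\label{eq-K0}
\pi_0\cF(X)\cong N_X/\fm N_X\cong\C[X^{\sn}]/\C[X]\ \oplus\ \bigoplus_{p\ge1}H^p(X,\DB^p).
\end{equation}
This proves part 1) of Theorem \ref{thm-main}. The equivalence of (b) and (c) follows by the graded Nakayama lemma, and (a) clearly implies (b). Condition (c) passes to orbit closures by the surjectivity in Theorem \ref{thm-DB}. Only (b)$\Rightarrow$(a) is left.

\section{Concluding the general case}\label{sec-unstable}

\subsection{}
We need a fact that does not involve group actions. It is a case of a question of Suslin on unimodular rows. The published results known to us, e.g.\ \cite{Rao}, bound the rank from below in terms of the dimension, so we include a proof.

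\begin{proposition}\label{prop-free}
Let $A$ be the local ring of a complex variety at a closed point. Then every finitely generated stably free $A[t]$-module is free.
\end{proposition}

This finishes the proof of Theorem \ref{thm-main}. Indeed, assume (b), and let $\cE$ be a vector bundle on $X$. Since $\rho(h(x,t))=\rho(x)$, the class of $h^*\cE$ in $K_0(X\times\A^1)$ comes from $K_0(X)$. So $h^*\cE$ becomes stably free, hence free, over $\cO_{X,x}[t]$ for every closed point $x$. By Quillen's patching theorem \cite[Chapter V]{Lam}, $h^*\cE$ is pulled back from $X$. Comparing $t=1$ with $t=0$ gives $\cE\cong\rho^*(\cE|_{O_0})$.

\subsection{Rigidity}
Let $Z$ be a closed subvariety of $\A^d$. A \emph{neighborhood} of $Z$ is an affine \'etale morphism $V\to\A^d$ which is an isomorphism over $Z$. For a presheaf $P$ on smooth varieties, let $P\langle Z\rangle$ be the colimit of $P(V)$ over all neighborhoods. This is functorial for morphisms of pairs $(\A^d,Z)$. We apply it also to $Z\times\A^1\subseteq\A^{d+1}$, with last coordinate $t$, and we write $i_0,i_1$ for the sections $t=0$ and $t=1$.

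The next proof adapts the rigidity method of Suslin, cf.\ \cite{SV}, and \cite{AD} for framed transfers. The contraction in its second step follows \cite[Section 6.7]{BLR}.

\begin{lemma}\label{lem-rigid}
Let $\EE$ be a motivic spectrum over $\C$, and put $\EE(V)=[\Sigma^\infty V_+,\EE]$. If $\xi\in\EE\langle Z\times\A^1\rangle$ is a torsion element with $i_0^*\xi=0$, then $\xi=0$.
\end{lemma}

\begin{proof}
It suffices to show, for all $Z$, that $i_1^*\xi=0$. The lemma then follows by applying this to $Z\times\A^1$ and to the pullback of $\xi$ under $(z,t,t')\mapsto(z,tt')$.

Let $S$ be the henselization of $\A^d$ along $Z$, so that $\EE\langle Z\rangle=\EE(S)$. After base change to $S$, the class $\xi$ lives on an affine \'etale $U\to\A^1_S$ with $U_Z=\A^1_Z$, and $\ell\xi=0$ there for some $\ell>0$. The sections $t=0$ and $t=1$ lift to sections $\sigma_0,\sigma_1:S\to U$, which we also regard as divisors. After shrinking $U$, they are cut out by $t$ and $t-1$. All closed points of $S$ lie in $Z$. Hence a closed subset of $U$ which is finite over $S$ lies in every open set containing $\A^1_Z$.

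\emph{Step 1: transfers.} Let $f$ be a regular function on an open subset of $U$ whose zero scheme is finite over $S$. Let $\theta$ be the Thom class of $0\in\A^1$ for the sphere spectrum. Purity for $U\to S$ and the trivialization $dt$ of the relative cotangent bundle give a trace map on cohomology with supports finite over $S$, see \cite{DJK}. Put
$$
\langle f,\xi\rangle:=\operatorname{tr}(f^*\theta\cdot\xi)\in\EE(S).
$$
This is a sum of local contributions from the connected components of the zero scheme. The construction commutes with base change, so $\langle f,\xi\rangle$ is constant in an $\A^1$-family of functions whose total zero scheme is finite over $S\times\A^1$. If $f$ vanishes simply along $\sigma_a$, then the contribution of $\sigma_a$ is $\sigma_a^*\xi$ times an invertible endomorphism of the sphere spectrum over $S$. A component near which $f=ug^\ell$ with a unit $u$ contributes zero. Indeed, $x\mapsto x^\ell$ has degree $\ell\in GW(\C)=\Z$, so $(ug^\ell)^*\theta=\ell\cdot(ug)^*\theta$.

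\emph{Step 2: a compactification.} By Zariski's main theorem, $U$ is open in a scheme $U_1$ which is finite over $\PP^1_S$. Since $\sigma_0$ is affine, the maps $H^1(U_1,\cO((m-1)\sigma_0))\to H^1(U_1,\cO(m\sigma_0))$ are surjective. These modules are noetherian, so the maps are bijective for large $m$. As $\cO(\sigma_0)|_{\sigma_0}$ is trivial, $\cO(m\sigma_0)$ then has a section without zeros on $\sigma_0$. We get a morphism $U_1\to\PP^1_S$ whose fiber over $\infty$ is $m\sigma_0$. Let $U_1\to\overline U\to\PP^1_S$ be its Stein factorization.

The points of $U$ which are isolated in their fibers over $\PP^1_S$ form an open set $U'$, and $U'$ embeds as an open subset $j:U'\to\overline U$. It contains $\A^1_Z$, because the morphism is non-constant on each line $\A^1_z$. The divisor $\sigma_0$ is ample on $\overline U$. Put $U_\infty=\overline U\setminus U'$.

\emph{Step 3: an $\ell$-th root.} Let $\Pic(\overline U,U_\infty)$ be the group of line bundles with a trivialization on $U_\infty$. The Kummer sequence embeds $\Pic(\overline U,U_\infty)/\ell$ into
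$$
H^2_{\text{\rm\'et}}(\overline U,j_!\mu_\ell)=H^2_{\text{\rm\'et}}(S,Rp_!\mu_\ell),\qquad p:U'\to S.
$$
By proper base change and its affine analog \cite{Gab}, this group can be computed over $Z$, where $p$ becomes $\A^1_Z\to Z$. So it is $H^0(Z,\Z/\ell)$, and the class of a divisor is its degree. Hence $\cO(\sigma_1-\sigma_0)\cong\cM^\ell$ in $\Pic(\overline U,U_\infty)$ for some $\cM$.

For large $m$, the trivialization of $\cM(m\sigma_0)$ on $U_\infty$ extends to a global section $s$. Its zero scheme $V(s)$ is proper over $S$ and lies in $U$, so it is finite and flat over $S$. By Nakayama's lemma, $t$ embeds $V(s)$ in $\A^1_S$, where it is cut out by the characteristic polynomial $g$ of $t$. Since $U'\to\A^1_S$ is \'etale and an isomorphism over $Z$, the function $g$ is an equation of $V(s)$ on an open set containing $\A^1_Z$. In particular, $\cM|_{\sigma_0}$ is trivial. Increasing $m$ and choosing $s$ again, we may thus assume that $V(s)$ is disjoint from $\sigma_0$.

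\emph{Step 4: a homotopy.} Let $e_a$ be the canonical section of $\cO(\sigma_a)$. The sections $s^\ell e_0$ and $e_1e_0^{\ell m}$ of $\cO(\sigma_1+\ell m\sigma_0)$ agree on $U_\infty$ and have no zeros there. So the zero scheme of the linear homotopy between them is finite over $S\times\A^1$. Trivialize the bundle on $U'$ so that these sections become functions $f_0$ and $f_1=(t-1)t^{\ell m}$. Then $\langle f_0,\xi\rangle=\langle f_1,\xi\rangle$. Each $f_a$ vanishes simply along $\sigma_a$ and is a unit times an $\ell$-th power near its other zeros. By Step 1, $\sigma_0^*\xi=0$ implies $\sigma_1^*\xi=0$.
\end{proof}

\begin{lemma}\label{lem-sheaves}
Let $\mathbf F$ be a strictly $\A^1$-invariant torsion sheaf and $P=H^i_{\mathrm{Nis}}(-,\mathbf F)$. Assume that $i\ge3$ or that $\mathbf F=\mathbf K^{MW}_r/n$. Then $i_0^*:P\langle Z\times\A^1\rangle\to P\langle Z\rangle$ is injective.
\end{lemma}

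\begin{proof}
The groups are torsion, so by Lemma \ref{lem-rigid} it suffices to represent $P$ by a motivic spectrum. This is possible if $\mathbf F$ is a term of a homotopy module, as is $\mathbf K^{MW}_r/n$.

In general we use a theorem of Bachmann \cite[Section 4]{Bac}, which builds on \cite{BY}: in characteristic zero, stabilization is an equivalence between the hearts of $2$-effective $S^1$-spectra and of $2$-effective motivic spectra. Thus the $2$-effective cover $\mathbf F'$ of $\mathbf F$ in the category of strictly $\A^1$-invariant sheaves is also that of a term $\mathbf M$ of a homotopy module. The maps $\mathbf F\leftarrow\mathbf F'\to\mathbf M$ are isomorphisms on second contractions. Their kernels and cokernels have Rost--Schmid complexes \cite[Chapter 5]{Mor} concentrated in degrees $0$ and $1$. Therefore $H^i(-,\mathbf F)\cong H^i(-,\mathbf M)$ for $i\ge3$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-free}}
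By induction on the number of free summands, it suffices to show that the kernel of a unimodular row $v\in A[t]^r$ is free. This is clear for $r\le2$, so let $r\ge3$. As $A$ is local, we may assume that $v(0)=e:=(1,0,\dots,0)$. The row is defined on $Z\times\A^1$ for some affine variety $Z\subseteq\A^d$. It extends to a morphism $v:U\to W:=\A^r\setminus0$ on a neighborhood of $Z\times\A^1$, with $v=e$ for $t=0$.

Put $n=(r-1)!$ and $\psi:W\to W$, $\psi(x)=(x_1^n,x_2,\dots,x_r)$. By Suslin's $n!$ theorem \cite[Chapter III]{Lam}, the kernel of the row $\psi$ is free on the quadric $\sum x_iy_i=1$, which is $\A^1$-equivalent to $W$. Vector bundles on smooth affine varieties are classified by $\A^1$-homotopy classes of maps \cite{Mor,AHW}. So it suffices to lift $v$ along $\psi$, up to $\A^1$-homotopy and after shrinking $U$.

Let $\Phi$ be the homotopy fiber of $\psi$ over $e$. The space $W$ is $\A^1$-$(r-2)$-connected, and $\psi$ acts on $\pi_{r-1}W=\mathbf K^{MW}_r$ as multiplication by $n$ \cite{Mor}. So $\Phi$ is connected, and $\pi_1\Phi$ is $\mathbf K^{MW}_3/2$ for $r=3$ and zero otherwise. By \cite{AFH}, the fundamental class $W\to K(\Z(r),2r-1)$ induces isomorphisms on homotopy sheaves tensored with $\Q$. Since $\psi$ multiplies this class by $n$, all $\pi_j\Phi$ are torsion sheaves. Hence Lemma \ref{lem-sheaves} applies to $H^{j+1}(-,\pi_j\Phi)$ for every $j\ge1$.

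As $W$ is $\A^1$-simply connected, the Moore--Postnikov tower of $\psi$ consists of principal fibrations $W^{(j+1)}\to W^{(j)}\to K(\pi_j\Phi,j+1)$ with $W^{(1)}=W$, see \cite[Section 6.1]{AF}. Suppose that $v$ has a lift $v_j$ to $W^{(j)}$ with $i_0^*v_j$ null. The obstruction to lifting $v_j$ is killed by $i_0^*$, so it vanishes after shrinking $U$. Choose a lift $v_{j+1}$. Then $i_0^*v_{j+1}$ differs from the null class by the action of an element of $H^j(-,\pi_j\Phi)\langle Z\rangle$. Correcting $v_{j+1}$ by the pullback of this element, we may assume that $i_0^*v_{j+1}$ is null. Once $j\ge\dim U=d+1$, all further obstruction groups vanish, and $v$ lifts along $\psi$. \qed

\section{The minimal rank case}\label{sec-minimal}

By \eqref{eq-K0}, we have to extend the vanishing in Theorem \ref{thm-DB} from $p>q$ to $p=q>0$. Replacing $G$ by a finite cover, we assume that all line bundles are $G$-linearized.

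\subsection{Flag varieties}
The following lemma is essentially due to Broer \cite{Bro}.

\begin{lemma}\label{lem-flag}
Let $\cL$ be an ample line bundle on a flag variety $G/Q$. Then $H^i(G/Q,\Omega^a\otimes\cL)=0$ for $i\ge a$, $i>0$.
\end{lemma}

\begin{proof}
Here $R=G\times^Q\fq$ has trivial canonical bundle and is projective over $\fg$. So $H^i(R,\cL)=0$ for $i>0$. The Koszul resolution now gives the vanishing for $i>a$, and it exhibits $\bigoplus_aH^a(G/Q,\Omega^a\otimes\cL)$ as a quotient of $H^0(R,\cL)$.

Choose a maximal torus $T\subseteq Q$ and positive roots such that the roots of $Q^u$ are negative. Let $\varrho$ be the half sum of the positive roots, and let $\lambda$ be the weight of $\cL$ at the base point. Suppose that the simple module $V_\mu$ occurs in $H^a(G/Q,\Omega^a\otimes\cL)$ with $a>0$.

Then $V_\mu$ occurs in $H^0(R,\cL)$, so there is a non-zero $Q$-equivariant morphism $\fq\to\Hom(V_\mu,\C_\lambda)$. It does not vanish on $\operatorname{Lie}T$, whose $Q$-conjugates are dense in $\fq$. So $\lambda$ is a weight of $V_\mu$, and $|\mu+\varrho|\ge|\lambda+\varrho|$.

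On the other hand, Bott's theorem shows that $\mu+\varrho$ is conjugate to $\lambda+\varrho-\gamma$, where $-\gamma$ is a sum of $a$ distinct roots of $Q^u$. We have $|\varrho-\gamma|\le|\varrho|$, because $\varrho-\gamma$ is a weight of $V_\varrho$. We have $(\lambda,\gamma)>0$, because $\cL$ is ample. Hence $|\mu+\varrho|<|\lambda+\varrho|$, a contradiction.
\end{proof}

\subsection{A vanishing theorem}
We use additive notation when line bundles are combined with $\Q$-divisors.

\begin{theorem}\label{thm-vanishing}
Let $Y$ be a smooth projective toroidal embedding of a space $G/H$ of minimal rank, with boundary $D$. Let $\cM$ be a line bundle, and let $\Delta$ be a $\Q$-divisor with $0\le\Delta\le D$ such that $\cM+\Delta$ is ample. Then
$$
H^p\big(Y,\Omega^q_Y(\log D)\otimes\cM\big)=0\qquad\text{for }p\ge q,\ p>0.
$$
\end{theorem}

\begin{proof}
We use induction on $\dim Y$. Since ampleness is open, we may assume that $\lfloor\Delta\rfloor=0$. Put $\cA=\cM+\Delta$, and write $H=Q^uK$ as in Lemma \ref{lem-Ressayre}. Since $Y$ is toroidal, $G/H\to G/Q$ extends to a morphism $\phi:Y\to G/Q$ \cite[Theorem 4.1]{Kno}. Its fiber $F$ over the base point is a smooth compactification of $L/K$ with boundary $D\cap F$. The group $Q^u$ acts trivially on $F$, and hence on the restriction to $F$ of every linearized line bundle.

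\emph{Step 1: a direction towards $G/Q$.} Embed $F$ by a multiple of $\cA$, and let $\hat x$ be a non-zero point of the affine cone over the base point of $L/K$. It is fixed by $[K^\circ,K^\circ]$. By Lemma \ref{lem-Ressayre} and Luna's criterion \cite{Lun}, its $[L,L]$-orbit is closed. So some homogeneous $[L,L]$-invariant of positive degree does not vanish at $\hat x$. Decomposing it under the center of $L$, we find a non-zero $L$-eigensection $z$ of a multiple $m\cA|_F$.

The divisor of $z$ is $mE|_F$ for an effective $\Q$-divisor $E$ supported on $D$, and $z$ gives an equivariant isomorphism
$$
m(\cA-E)\cong\phi^*\cL
$$
for a line bundle $\cL$ on $G/Q$. As $L$ is reductive, $\cL$ is a direct summand of $\phi_*(m\cA)$. We may replace $z$ by a power. For large $m$, the homogeneous bundle $\phi_*(m\cA)\otimes\cO_{G/Q}(-1)$ is globally generated by Serre vanishing. Hence $\cL$ is ample, and $\cA-sE$ is ample for $0\le s<1$.

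\emph{Step 2: moving in this direction.} Put $\cM_s=\cM+\lfloor\Delta-sE\rfloor$. As $s$ grows from $0$ to $1$, this line bundle passes from $\cM$ to $\cM_1$. It drops immediately after finitely many values $s<1$. Split each drop into steps from a line bundle $\cN$ to $\cN(-D_j)$. At such a step we have $\cA-sE=\cN+\Delta'$ with $0\le\Delta'\le D-D_j$. So the induction hypothesis applies to $\cN|_{D_j}$ on $D_j$, whose boundary is $D'=(D-D_j)|_{D_j}$. The residue sequence
$$
0\to\Omega^q_{D_j}(\log D')\to\Omega^q_Y(\log D)|_{D_j}\to\Omega^{q-1}_{D_j}(\log D')\to0
$$
shows that $H^p(D_j,\Omega_Y^q(\log D)\otimes\cN)=0$ for $p\ge q$, $p>0$. In this range,
$$
H^p\big(Y,\Omega^q_Y(\log D)\otimes\cN(-D_j)\big)\to H^p\big(Y,\Omega^q_Y(\log D)\otimes\cN\big)
$$
is therefore surjective. It remains to prove the vanishing for $\cM_1$.

\emph{Step 3: the fibers.} Let $\Delta_1$ be the fractional part of $\Delta-E$. Then $m(\cM_1+\Delta_1)\cong\phi^*\cL$. The restriction of this bundle to $F$ is trivial, with $L$ acting by a character $\chi$. Choose a connected finite cover $\tilde L$ of $L$ on which $\chi$ has an $m$-th root $\chi'$. The $m$-th power of $\cM_1|_F\otimes\chi'^{-1}$ has an invariant trivialization over $L/K$, which defines a $\mu_m$-cover $\tilde F\to L/K$ with an action of $\tilde L$. By \cite[Section 3]{EV}, the space
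$$
H^{b,c}:=H^b\big(F,\Omega^c_F(\log(D\cap F))\otimes\cM_1\big),
$$
twisted by $\chi'^{-1}$, is a direct summand of the $c$-th graded piece of the Hodge filtration on $H^{b+c}(\tilde F,\C)$.

This has two consequences. First, $\tilde L$ acts trivially on $H^*(\tilde F,\C)$, so it acts on $H^{b,c}$ by the character $\chi'$. Second, each component of $\tilde F$ is homogeneous under $\tilde L$ with isotropy algebra $\operatorname{Lie}K$. By Lemma \ref{lem-Ressayre}, its cohomology embeds into $H^*(\tilde L,\C)$. This is an exterior algebra on classes of degree $2k-1$ and Hodge type $(k,k)$, for various $k$ \cite[Th\'eor\`eme 9.1.5]{Del}. Hence $H^{b,c}=0$ unless $b<c$ or $b=c=0$.

\emph{Step 4: the base.} The sheaf $\Omega^q_Y(\log D)$ is filtered with quotients $\phi^*\Omega^a_{G/Q}\otimes\Omega^c_\phi(\log D)$, where $a+c=q$. So it suffices to consider the groups
$$
H^i\Big(G/Q,\ \Omega^a\otimes R^b\phi_*\big(\Omega^c_\phi(\log D)\otimes\cM_1\big)\Big),\qquad i+b=p.
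$$
The direct image is the homogeneous bundle with fiber $H^{b,c}$. By Step 3 it is a sum of copies of an $m$-th root of $\cL$, which is ample. By Step 3 and Lemma \ref{lem-flag}, the group can be non-zero only if $b<c$ or $b=c=0$, and at the same time $i<a$ or $i=a=0$. This forces $p<q$ or $p=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-minimal}}
Let $O$ be an orbit of $X$. It has minimal rank by Lemma \ref{lem-Ressayre}. Let $\overline X$ be an equivariant projective closure of the affine variety $\overline O\subseteq X$, and take $\pi:Y\to\overline X$ and $E_\pi$ as in (\ref{sub-toroidal}). For $k>0$ and small $\varepsilon>0$, Theorem \ref{thm-vanishing} applies to
$$
\cM=\pi^*\cO(k)-D,\qquad\Delta=D-\varepsilon E_\pi.
$$
Taking $k$ large, we conclude from the Leray spectral sequence and Serre vanishing that $R^p\pi_*\Omega^p_Y(\log D)(-D)=0$ for $p>0$.

Now let $Z'\subseteq X$ be a closed $G$-stable subvariety in which $O$ is open, and put $Z=Z'\setminus O$. Since $\overline O$ is affine, \eqref{eq-excision} gives $H^p(Z',Z;\DB^p)=0$ for $p>0$. Induction on the number of orbits yields $H^p(X,\DB^p)=0$ for $p>0$. By \eqref{eq-K0}, we get $N_X/\fm N_X\cong\C[X^{\sn}]/\C[X]$. \qed

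\section{Examples}\label{sec-examples}

\subsection{Proof of Corollary \ref{cor-classical}}
Horospherical spaces have minimal rank, and so does a reductive group under left and right multiplication. Thus (i) and (ii) are cases of Theorem \ref{thm-minimal} in which $O_0$ is a point.

A spherical module satisfies (b), so (iii) follows from part 3) of Theorem \ref{thm-main}. The listed examples are orbit closures in $\C^m\otimes\C^n$ under $\mathrm{GL}_m\times\mathrm{GL}_n$, in $S^2\C^n$ and $\Lambda^2\C^n$ under $\mathrm{GL}_n$, and in $\C^n\oplus\C^m$ under $\mathrm{SO}_n\times\C^*\times\mathrm{GL}_m$. Note that the symmetric matrices are not covered by Theorem \ref{thm-minimal}.

\subsection{Counterexamples outside minimal rank}
Invariant polynomials of the isotropy algebra give functions on $I_X^{\sn}$ which need not be regular on $I_X$.

\begin{proposition}\label{prop-counter}
Let $H\subseteq G$ be a reductive spherical subgroup such that $\C[\fg]^G\to\C[\fh]^H$ is not surjective. Then the $(G\times\C^*)$-space $G/H\times\C^*$ has a normal affine embedding $X$ with a fixed point and with $K_0(X)\neq\Z$.
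\end{proposition}

\begin{proof}
Let $V\subseteq\C[G/H]$ be a finite-dimensional submodule which generates the algebra. Let $k$ exceed the pole orders of its elements along the boundary divisors of a normal compactification of $G/H$. Let $X$ be the normalization of $\Spec\C[t,t^kV]$, graded by the powers of $t$. It has a fixed point, and its open orbit is $\{t\ne0\}=G/H\times\C^*$. If $ft\in\C[X]$ with $f\in\C[G/H]$, then all pole orders of $f$ are less than one. So the degree one part of $\C[X]$ is $\C t$.

Take $\varphi\in\C[\fh]^H$ outside the image of $\C[\fg]^G$. It defines the function $\tilde\varphi=\varphi(\Ad(g^{-1})\xi)$ on the part of $I_X$ over the open orbit. This function is integral over $\C[\fg]^G$. Hence $t\tilde\varphi$, extended by zero, belongs to $\C[I_X^{\sn}]$.

If it were regular on $I_X$, then comparing degrees would give a polynomial $\varphi'\in\C[\fg]$ with $\varphi'(\Ad(g)\eta)=\varphi(\eta)$ for all $g\in G$ and $\eta\in\fh$. Averaging $\varphi'$ over a maximal compact subgroup of $G$ would give an invariant extension of $\varphi$. So $I_X$ is not seminormal, and Theorem \ref{thm-main} applies.
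\end{proof}

The hypothesis holds if $H\neq G$ is connected and contains a maximal torus of $G$, because the Weyl group of $H$ is then smaller than that of $G$.

\subsection{A family of hypersurfaces}
For $n\ge3$ and $m\ge1$, the normal variety
$$
X=\{x_1^2+\dots+x_n^2=w^m\}\subseteq\C^{n+1}
$$
is spherical under $\mathrm{SO}_n\times\C^*$, and the origin is a fixed point. Its open orbit has minimal rank exactly if $n$ is even. In this case all vector bundles on $X$ are trivial, for every $m$.

Now let $n=3$. The relevant wonderful variety is $\PP^1\times\PP^1$, which also underlies the counterexamples in \cite{AKP}. Identify $\mathfrak{so}_3$ with $\C^3$. Over the open orbit $w\neq0$, the variety $I_X$ is given by $\xi=ax$ with $a\in\C$. Since
$$
(aw^j)^2=(\xi,\xi)\,w^{2j-m},
$$
the function $aw^j$ extends by zero to an element of $\C[I_X^{\sn}]$ whenever $j>m/2$. On the other hand, an $\mathrm{SO}_3$-invariant regular function of weight one on $I_X$ is, over the open orbit, a multiple of $(x,\xi)=aw^m$ by a polynomial in $w$. So $aw^j$ is not regular for $j<m$. Thus $X$ carries a non-trivial vector bundle for every $m\ge3$. This agrees with the criterion for $K_0$-regularity of isolated hypersurface singularities in \cite{She}.

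\end{document}
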